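\documentclass[10pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\cI}{\mathcal I}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\avg}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\var}{Var}

\title{Multifractal Eigenvectors of Critical Hierarchical Band Matrices}
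\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $H$ be an $N\times N$ Gaussian matrix, real symmetric ($\beta=1$) or complex Hermitian ($\beta=2$), whose variances decay like $W/d(x,y)^2$, where $d$ is the dyadic hierarchical distance and $W$ is the band width. This is the ultrametric ensemble at the critical point of its Anderson transition. Its eigenvectors have been predicted to be multifractal.

We prove this prediction in the bulk for every sufficiently large $W$, which stays fixed as $N\to\infty$. For $q>1$ the fractal dimensions at energy $E$ are $D_q=1-q\gamma(E)+O_q(W^{-5/4})$, where $\gamma(E)=2/(\beta W(4-E^2)\log2)$. Most eigenvectors are carried by about $N^{1-\gamma}$ sites, and the infinite-volume operator has purely singular continuous spectrum in the bulk. Earlier theorems on this ensemble concern its two phases and leave the critical point open.

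One step of the proof parallels an argument of He and Marcozzi, who estimate the error of a self-consistent equation in the Fourier modes of the variance profile. In our setting the entrywise local law is false, but the low modes remain under control on all scales.
\end{abstract}

\section{Introduction}

Given a normalized eigenvector $\mathbf u\in\mathbb C^N$ of a disordered Hamiltonian, its \emph{fractal dimensions} $D_q$ are defined by the scaling
\[
\sum_x|u(x)|^{2q}\approx N^{-(q-1)D_q},\qquad q>1.
\]
A localized vector has $D_q=0$, a flat one has $D_q=1$, and a vector spread evenly over $N^D$ sites has $D_q=D$. The vector is \emph{multifractal} if $D_q$ depends on $q$.

In physics, multifractality is the signature of the critical point of the Anderson transition. This goes back to Wegner \cite{Weg}; see \cite{EM} for a review. The standard test case is the band matrix of \cite{MFDQS}, with variances $S_{xy}\asymp W/(W+|x-y|)^2$, which is expected to be critical for every fixed $W$. Fyodorov, Ossipov and Rodriguez \cite{FOR} replaced $|x-y|$ by a hierarchical distance. For the resulting \emph{ultrametric ensemble} they predicted a transition at the same decay exponent, with multifractal eigenvectors at the transition. According to nonrigorous sigma-model computations \cite{MFDQS,ROF}, in both models $1-D_q$ is asymptotically proportional to $q/W$ for large $W$.

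The rigorous results concern the two sides of the transition. For the ultrametric ensemble with $W=1$ and variances of order $d(x,y)^{-2-a}$, von Soosten and Warzel proved localization for $a>0$ and delocalization for $a<-1/2$ \cite{SW1,SW2}. The critical point is $a=0$. For Euclidean band matrices, the method of self-consistent equations \cite{EKYY,HM} was followed by flow methods, which give delocalization in all dimensions when $W$ grows with $N$ \cite{YY,ER,DYYY2,DYYY3,LY}. Lower bounds on the localization length for power-law profiles are given in \cite{FYY}, and the one-dimensional finite-size crossover $W^2\asymp N$ is described in \cite{GR}. Eigenvectors that are neither localized nor ergodic occur in Rosenzweig--Porter models \cite{SW3,Ben,CEH}, but in the basic example they have a single fractal dimension. Multifractality is known for some quantum billiards with a point scatterer \cite{KU}. To our knowledge it has not been proved at an Anderson transition.

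In this paper we prove it for the critical ultrametric ensemble with large fixed $W$, and we identify the leading order of the dimensions. The main object is the local density of states $\im G_{xx}(E+\ii\eta)$, where $G(z)=(H-z)^{-1}$. We show that its $q$th moment grows like $\eta^{-q(q-1)\gamma}$, as for a lognormal variable. The exponent comes from the Fourier transform $\widehat s$ of the variance profile. With $\mu$ the Stieltjes transform of the semicircle law at $E+\ii0$,
\begin{equation}\label{modesum}
\gamma\log N\approx\frac1{2\beta(\im\mu)^2}\,\frac1N\sum_{p\neq0}\frac1{1-\widehat s(p)}.
\end{equation}
At criticality every dyadic shell of low modes contributes the same amount, of order $1/W$, to this sum.

Our use of integration by parts for the low modes parallels that of He and Marcozzi \cite{HM}. They expand the error of a self-consistent equation in the eigenmodes of $S$. A low mode is flat, so the corresponding coefficient is an average, and integration by parts together with the Ward identity bounds it much better than a single entry. In \cite{HM} this gain is fed back into an entrywise local law. Here no such law exists, since our result implies that $\im G_{xx}\to0$ in probability as $\eta\to0$. We therefore close the estimates on the low modes alone, treating one shell at a time. The entry $G_{xx}$ is then an exponential martingale, up to an error governed by these modes.

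The main difficulty is that $W$ is fixed while the number of shells diverges. An error of size $W^{-10}$ per shell would eventually destroy the estimate, and events of probability $e^{-W}$ occur on a positive fraction of the shells. We handle the rare events with a convex functional that obeys a contracting recursion on the whole probability space. The mean, which does not contract, is handled by integration by parts in the trace of $H$.

Several other ingredients are borrowed. Running a matrix Brownian motion level by level, along characteristics, is the approach of \cite{SW1,SW2}; the characteristics go back to Pastur \cite{Pas}. The straight characteristic that we use is that of \cite{YY}. Lemma \ref{lem:step} is a quantitative form of a classical argument for deformed Gaussian matrices \cite{PS}. We use both the hierarchical structure and the Gaussian law, and we make no claim about the Euclidean model or about small $W$.

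\section{The main results}

Fix $\beta\in\{1,2\}$ and put $b=2/\beta-1$. For $W\in\mathbb N$ and $r\ge0$ set
\[
N_r=2^rW,\qquad \tau_r=2^{-r-1},\qquad\text{so that}\qquad N_r\tau_r=W/2.
\]
Let $\Phi_r$ be an $N_r\times N_r$ GOE ($\beta=1$) or GUE ($\beta=2$) matrix with $\E|(\Phi_r)_{xy}|^2=(1+b\delta_{xy})/N_r$. Define
\begin{equation}\label{model}
H_0=\sqrt{\tau_0}\,\Phi_0,\qquad H_r=H_{r-1}\oplus\widetilde H_{r-1}+\sqrt{\tau_r}\,\Phi_r,
\end{equation}
where $\widetilde H_{r-1}$ has the law of $H_{r-1}$ and all the matrices $\Phi_r$, $\widetilde H_r$ are independent. We study $H=H_n$, of size $N=N_n$.

The \emph{blocks of level $r$} are the intervals $\{jN_r+1,\dots,(j+1)N_r\}$. Let $P_r$ be the orthogonal projection onto the vectors that are constant on these blocks. The entries of $H$ are independent up to symmetry, with
\[
\E|H_{xy}|^2=(1+b\delta_{xy})S_{xy},\qquad S=\sum_{r=0}^n\tau_rP_r.
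\]
Thus $S_{xy}\le1/W$ and $\sum_yS_{xy}=1-\tau_n$. Moreover $S_{xy}\asymp W/d(x,y)^2$, where $d(x,y)$ is the size of the smallest block containing $x$ and $y$. The permutations that preserve the block structure preserve the law of $H$ and act transitively on the sites.

Fix $\kappa\in(0,1)$ and $Q\ge2$, and let $\cI=[-2+\kappa,2-\kappa]$. For $E\in\cI$ put
\begin{equation}\label{gamma}
\gamma(E)=\frac{2}{\beta W(4-E^2)\log2},\qquad\vartheta=W^{-5/4}.
\end{equation}
Constants $C,c$ depend only on $\kappa$ and $Q$. Constants $K$ may also depend on $W$, but never on $n$, $E$ or $\eta$. \emph{Throughout the paper, $W\ge W_0(\kappa,Q)$ with $W_0$ sufficiently large.} In particular $\vartheta$ is much smaller than $\gamma(E)\asymp1/W$.

\subsection{Local density of states and fractal dimensions}

\begin{theorem}[Moments of the local density of states]\label{th:ldos}
For all $n\ge0$, all sites $x$, and all $E\in\cI$, $1/N\le\eta\le1$ and $q\in[-Q,Q]$,
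\[
K^{-1}\eta^{-q(q-1)\gamma(E)+\vartheta}\le\E\bigl(\im G_{xx}(E+\ii\eta)\bigr)^q\le K\eta^{-q(q-1)\gamma(E)-\vartheta}.
\]
\end{theorem}

Let $\lambda_\alpha$ and $\mathbf u_\alpha$ be the eigenvalues and normalized eigenvectors of $H$. For an interval $J$, set
\[
I_q(J)=\frac1N\,\E\sum_{\alpha:\lambda_\alpha\in J}\ \sum_x|u_\alpha(x)|^{2q},\qquad\gamma_J=\max_{E\in J}\gamma(E).
\]

\begin{theorem}[Multifractality]\label{th:multi}
Let $J\subset\cI$ be a compact interval with nonempty interior. For $1\le q\le Q$ and $n\ge n_0(\kappa,Q,W,J)$,
\[
\Bigl|\frac{\log I_q(J)}{\log N}+(q-1)(1-q\gamma_J)\Bigr|\le2\vartheta.
\]
\end{theorem}

\begin{remark}
In other words, $D_q=1-q\gamma_J+O(\vartheta/(q-1))$. We do not prove that the limit defining $D_q$ exists. The theorem places all its limit points in an interval, and for $q=2,3,\dots,\lfloor Q\rfloor$ these intervals are disjoint subsets of $(0,1)$.
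\end{remark}

\subsection{Fractal support and singular continuous spectrum}

Let $\varsigma=C_1W^{-9/8}$, where $C_1$ is a sufficiently large constant. Then $\varsigma$ is also much smaller than $\gamma(E)$. For $\lambda_\alpha\in\cI$ define
\[
\cT_\alpha=\bigl\{x:\ N^{-1+\gamma(\lambda_\alpha)-\varsigma}\le|u_\alpha(x)|^2\le N^{-1+\gamma(\lambda_\alpha)+\varsigma}\bigr\}.
\]

\begin{theorem}[Fractal support]\label{th:supp}
With probability tending to one as $n\to\infty$, there are at least $N/K$ eigenvalues in $\cI$, and all but at most $N^{1-\vartheta}$ of them satisfy
\[
\sum_{x\notin\cT_\alpha}|u_\alpha(x)|^2\le N^{-\vartheta}.
\]
\end{theorem}

Such an eigenvector has almost all its mass on at most $N^{1-\gamma+\varsigma}$ sites, while no set of fewer than $N^{1-\gamma-\varsigma}/3$ sites carries half of its mass.

As $n\to\infty$, the entries of the matrices \eqref{model} converge almost surely to those of an infinite matrix $H_\infty$.

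\begin{theorem}[Singular continuous spectrum]\label{th:sc}
Almost surely, $H_\infty$ is essentially self-adjoint on the finitely supported vectors of $\ell^2(\mathbb N)$, and its spectrum contains $\cI$. Its spectral measure $\varrho_x$ at any site $x$ satisfies
\[
\limsup_{\eta\to0}\Bigl|\frac{\log\varrho_x([E-\eta,E+\eta])}{\log\eta}-(1-\gamma(E))\Bigr|\le\varsigma\qquad\text{for $\varrho_x$-almost every }E\in\cI.
\]
In particular, the spectrum in $\cI$ is purely singular continuous.
\end{theorem}

\section{Preliminaries}

We write $\avg A$ for the normalized trace of a matrix, and $\norm\xi_p$ for the $L^p$ norm of a random variable. We also use the Orlicz norm $\norm\xi_\psi=\inf\{a>0:\E e^{|\xi|/a}\le2\}$. It satisfies the triangle inequality, for integrals as well as for sums, and
\begin{equation}\label{psi}
\norm\xi_p\le Cp\norm\xi_\psi,\qquad\E e^{\lambda|\xi|}\le2^{\lambda\norm\xi_\psi}\quad\text{if }0\le\lambda\norm\xi_\psi\le1.
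\end{equation}
If $\xi\ge0$ and $\P(\xi>pa)\le e^{-p}$ for all $p\ge2$, then $\norm\xi_\psi\le Ca$. A continuous martingale starting at zero, with quadratic variation at most $a^2$, satisfies $\norm{\sup_t|M_t|}_\psi\le Ca$.

For the resolvent $G$ of a Hermitian matrix $H$ at $z=E+\ii\eta$ we have the Ward identity
\begin{equation}\label{ward}
\norm{G\mathbf e_x}^2=\norm{G^*\mathbf e_x}^2=\eta^{-1}\im G_{xx}.
\end{equation}
By Jensen's inequality for the spectral measure,
\begin{equation}\label{trivial}
\eta\,\norm{(H-z)\mathbf e_x}^{-2}\le\im G_{xx}\le\eta^{-1}.
\end{equation}

\begin{lemma}[Gaussian tools]\label{lem:gauss}
Let $V$ be a centred Gaussian matrix of class $\beta$ with independent entries and $\E|V_{xy}|^2=(1+b\delta_{xy})S_{xy}$. Let $A$ be a deterministic matrix of the same class, and let $G=(A+V-z)^{-1}$.
\begin{itemize}
\item[(i)] We have $\E(VG)_{xw}=-\sum_yS_{xy}\E(G_{yy}G_{xw}+bG_{yx}G_{yw})$.
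\item[(ii)] Let $F=\tr(TG)$ with $T$ deterministic, viewed as a function of a standard Gaussian vector. Then $|\nabla F|^2\le2\max_{x,y}S_{xy}\,\norm{GTG}_{\mathrm{HS}}^2$, and
\[
\var F\le\E|\nabla F|^2,\qquad\norm{F-\E F}_p\le C\sqrt p\,\norm{\,|\nabla F|\,}_p\quad(p\ge2).
\]
\end{itemize}
\end{lemma}

Part (i) is Gaussian integration by parts, and the gradient bound follows from $\dd G=-G\,\dd V\,G$. The last two bounds are the Gaussian Poincar\'e inequality and the Maurey--Pisier inequality \cite{Pis}.

\begin{lemma}\label{lem:harnack}
Let $f$ be the Stieltjes transform of a probability measure on $\mathbb R$. For $z,z'$ in the upper half-plane, put $\chi=1+|z-z'|/\im z'$. Then
\begin{equation}\label{harnack}
\frac{\im f(z')}{\im z'}\le\chi^2\,\frac{\im f(z)}{\im z},\qquad|f(z')-f(z)|\le\chi\,|z-z'|\,\frac{\im f(z)}{\im z}.
\end{equation}
\end{lemma}

\begin{proof}
Both bounds follow from $|\lambda-z|\le\chi|\lambda-z'|$ for real $\lambda$.
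\end{proof}

For $E\in\cI$ we set $\mu=\frac12(-E+\ii\sqrt{4-E^2})$, so that $|\mu|=1$, $\mu+\bar\mu=-E$ and $\im\mu\ge c$. We use three small parameters,
\[
\eps=W^{-1/200},\qquad\Psi=W^{-5/6},\qquad\nu=W^{-9/10}.
\]
Finally, $r_0$ is the smallest level with $\tau_{r_0}\le\eps^2$. It depends only on $W$.

\section{Flow equation for $G$ and Fourier space analysis}

Label the blocks of level $0$ by $(\mathbb Z/2\mathbb Z)^n$, so that those of level $r$ are the cosets of $(\mathbb Z/2\mathbb Z)^r$. Then $S$ is a convolution, and $P_r$ projects onto the characters that are trivial on this subgroup. The $k$th shell of modes is the range of $P_{k-1}-P_k$. It has dimension $N/N_k$, and $S$ acts on it as $1-2^{-k}$. Each shell therefore contributes $1/W$ to the normalized sum in \eqref{modesum}. Projecting the diagonal of $G$ onto the low modes means averaging it over a block.

We switch on the terms $\tau_rP_r$ one after the other, following the block that contains the site $1$. Put $t_r=1-\tau_r$, so that $t_r-t_{r-1}=\tau_r$. Let $B_r$ be independent matrix Brownian motions with $B_r(\tau_r)=\sqrt{\tau_r}\Phi_r$, and set
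\[
H(t)=H_{r-1}\oplus\widetilde H_{r-1}+B_r(t-t_{r-1}),\qquad t_{r-1}<t\le t_r.
\]
Let $\cG_r$ be generated by $H_0$, $\widetilde H_0,\dots,\widetilde H_{r-1}$ and $B_1,\dots,B_r$. For $E\in\cI$ define
\[
z(t)=E+(1-t)\mu,\qquad z_r=z(t_r),\qquad m_t(z)=\avg{(H(t)-z)^{-1}},\qquad\delta(t)=m_t(z(t))-\mu.
\]
We also write $f_r=m_{t_r}$. The quantity $\delta(t)$ is the error in the lowest mode present at time $t$.

In this section $G=(H(t)-z(t))^{-1}$ and $\eta=\im z(t)$. On level $r$ we have $\eta\asymp\tau_r$ and $N_r\eta\asymp W$. For a fixed spectral parameter, It\^o's formula reads
\begin{equation}\label{itofixed}
\dd G=-G\,\dd B_r\,G+\bigl(\avg GG^2+bN_r^{-1}G^3\bigr)\dd t.
\end{equation}
Differentiating $j$ times in $z$ and adding the motion of $z(t)$, we find for $X_j=(G^{j+1})_{11}$ that
\begin{multline}\label{ito}
\dd X_j=-\sum_{i=1}^{j+1}(G^i\,\dd B_r\,G^{j+2-i})_{11}\\
+\Bigl[(j+1)\delta X_{j+1}+\sum_{i=1}^j(j+1-i)\avg{G^{i+1}}X_{j+1-i}+\frac b{N_r}\binom{j+2}2X_{j+2}\Bigr]\dd t.
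\end{multline}
The $X_j$ are continuous at the times $t_r$, because a direct sum does not change them. Put
\[
Y=\im X_0,\qquad v_j=\eta^jX_j/Y\quad(j\ge1).
\]
By \eqref{ward}, $|v_j|\le1$.

The martingale part of $X_0$ has brackets $\frac2{\beta N_r}(Y/\eta)^2\dd t$ with its conjugate and $\frac2{\beta N_r}X_1^2\dd t$ with itself. Hence
\begin{equation}\label{dY}
\frac{\dd Y}Y=\dd M+\Bigl[\frac{\im(\delta v_1)}\eta+\frac{b\im v_2}{N_r\eta^2}\Bigr]\dd t,\qquad\dd[M]=\frac{1-\re v_1^2}{\beta N_r\eta^2}\,\dd t.
\end{equation}
Here $M$ is a continuous martingale, which we start from zero at time $t_{r_0}$. For its filtration we regard $H_{r_0}$ and all later $\widetilde H_r$ as known from the start. The leading part of $[M]$ is the same on every level:
\begin{equation}\label{sigma}
\int_{t_{r-1}}^{t_r}\frac{\dd t}{\beta N_r\eta^2}=\frac1{\beta W(\im\mu)^2}=:\sigma^2=2\gamma(E)\log2.
\end{equation}
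The next proposition bounds the remaining terms through the low modes.

\begin{proposition}\label{prop:flow}
Let $k\ge r_0$. Suppose that for $r_0<r\le k$ the random variables $\Lambda_r\ge0$ satisfy
\begin{equation}\label{hyp}
\frac1{\tau_r}\int_{t_{r-1}}^{t_r}|\delta|\,\dd t\le\Lambda_r,\qquad\frac1{\tau_r}\int_{t_{r-1}}^{t_r}\bigl(\tau_r|m_t'|+\tau_r^2|m_t''|\bigr)\dd t\le C(\eps+\Lambda_r),
\end{equation}
where the derivatives are evaluated at $z(t)$. Put
\[
U_r=\sup_{t_{r-1}\le t\le t_r}(|v_1|+|v_2|)\le2,\qquad\cR=\sum_{r_0<r\le k}U_r(\Lambda_r+W^{-1}).
\]
\begin{itemize}
\item[(i)] At time $t_k$ we have $[M]\le2\sigma^2k$ and
\[
[M]=\sigma^2(k-r_0)+O(\cR),\qquad\log\frac{Y(t_k)}{Y(t_{r_0})}=M-\frac12[M]+O(\cR).
\]
\item[(ii)] There are $\cG_r$-measurable $Z_r\ge0$, with $\norm{Z_r}_\psi\le CW^{-1/2}$ conditionally on $\cG_{r-1}$, such that
\[
\sum_{r_0<r\le k}U_r\le C+C\sum_{r_0<r\le k}(\Lambda_r+Z_r).
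\]
\end{itemize}
\end{proposition}

\begin{proof}
Part (i) follows from \eqref{dY}, \eqref{sigma} and the first bound in \eqref{hyp}.

For (ii), let $j\in\{1,2\}$. By \eqref{ward}, the martingale part of $X_j$ has quadratic variation at most $CY^2N_r^{-1}\eta^{-2j-2}\dd t$. We combine \eqref{ito}, \eqref{dY} and $\dd\eta=-\eta\,\dd t/(1-t)$ to get
\[
\dd v_j=-\frac{jv_j}{1-t}\,\dd t+\dd M_j+R_j\,\dd t.
\]
Here $M_j$ has quadratic variation at most $C(N_r\eta^2)^{-1}\dd t$, and
\[
|R_j|\le\frac C{\tau_r}\Bigl[|\delta|+W^{-1}+\bigl(\tau_r|m_t'|+\tau_r^2|m_t''|\bigr)U_r\Bigr].
\]
The term $W^{-1}$ includes the It\^o corrections from the division by $Y$. Define
\[
Z_r=W^{-1}+\sum_{j=1}^2\ \sup_{t_{r-1}\le t\le t_r}\Bigl|\int_{t_{r-1}}^t\Bigl(\frac{2\tau_r}{1-s}\Bigr)^j\dd M_j(s)\Bigr|.
\]
These martingales have quadratic variation at most $C/W$, which gives the bound on $Z_r$.

Let $V_r$ be the value of $|v_1|+|v_2|$ at time $t_r$. Since $1-t$ is halved on each level, variation of constants and \eqref{hyp} give
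\[
U_r\le V_{r-1}+C(\eps U_r+\Lambda_r+Z_r),\qquad V_r\le\tfrac12V_{r-1}+C(\eps U_r+\Lambda_r+Z_r).
\]
We sum over $r$, use $V_{r_0}\le2$, and absorb the term $C\eps\sum_rU_r$.
\end{proof}

\section{Proofs of the main results}

The following proposition contains the estimates on the low modes and is the heart of the argument. It is proved in Section \ref{sec:low}.

\begin{proposition}\label{prop:low}
Let $E\in\cI$. There are nonnegative $\cG_r$-measurable random variables $\Lambda_r,\zeta_r$, for $r\ge r_0$, with the following properties.
\begin{itemize}
\item[(i)] The bounds \eqref{hyp} hold for all $r>r_0$.
\item[(ii)] We have $\Lambda_{r_0}=\zeta_{r_0}$ and $\E e^{\zeta_{r_0}/\Psi}\le2$. For $r>r_0$,
\[
\Lambda_r\le\tfrac35\Lambda_{r-1}+\zeta_r,\qquad\E\bigl[e^{\zeta_r/\Psi}\,\big|\,\cG_{r-1}\bigr]\le2.
\]
\item[(iii)] We have $\norm{\delta(t)}_\psi\le C\Psi$ for all $t\in[t_{r_0},1)$.
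\end{itemize}
\end{proposition}

\subsection{Proof of Theorem \ref{th:ldos}}

By symmetry we take $x=1$. The moments of $\norm{H_n\mathbf e_1}$ are bounded uniformly in $n$. So \eqref{trivial} proves the theorem if $\eta\ge\tau_{r_0}$ or $n\le r_0$. It also shows that every exponential moment of $|\log Y(t_{r_0})|$ is bounded uniformly in $E$.

In the remaining case, let $k\in[r_0,n]$ be the largest level with $\tau_k\ge\eta$. Then $\eta\le\tau_k\le2W\eta$. By \eqref{harnack}, $\im G_{11}(E+\ii\eta)$ agrees up to a factor $K$ with
\[
Y_*=\im\bigl((H_n-z_k)^{-1}\bigr)_{11}.
\]
It is therefore enough to estimate $\E Y_*^q$.

\medskip\noindent\textbf{Step 1. The levels up to $k$.}
We claim that
\begin{equation}\label{Rexp}
\E e^{\lambda\cR}\le\exp\bigl(C\lambda(1+kW^{-4/3}\log^2W)\bigr),\qquad1\le\lambda\le W^{1/2}.
\end{equation}
Put $a=\Psi\log^2W$. Then $U_r(\Lambda_r+W^{-1})\le2aU_r+2(\Lambda_r-a)_+$. Proposition \ref{prop:low}(ii) gives $\Lambda_r\le\sum_{j\le r}(3/5)^{r-j}\zeta_j$, and hence
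\[
(\Lambda_r-a)_+\le\sum_{j\le r}(3/5)^{r-j}(\zeta_j-2a/5)_+.
\]
With Proposition \ref{prop:flow}(ii), and with $Z_{r_0}=0$, we obtain
\[
\cR\le C+C\sum_{r=r_0}^k\bigl[a(\zeta_r+Z_r)+(\zeta_r-2a/5)_+\bigr].
\]
Conditionally on $\cG_{r-1}$, the first term in the bracket has $\psi$-norm at most $CaW^{-1/2}=CW^{-4/3}\log^2W$. For the second term we use $C\lambda\le1/(2\Psi)$, which gives
\[
\E\bigl[e^{C\lambda(\zeta_r-2a/5)_+}\,\big|\,\cG_{r-1}\bigr]\le1+2e^{-(\log W)^2/5}.
\]
For $r=r_0$ the same bounds hold without conditioning. Now \eqref{Rexp} follows from \eqref{psi}, the Cauchy--Schwarz inequality and successive conditioning.

\medskip\noindent\textbf{Step 2. The levels beyond $k$.}
After time $t_k$ we freeze the spectral parameter at $z_k$. By \eqref{itofixed}, equation \eqref{dY} remains valid with $m_t(z_k)$ in place of $\delta$. The remaining time is at most $\tau_k$. So $[M]$ increases by at most $C$, and the additional drift is at most $C+C\cJ$, where
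\[
\cJ=\frac1{\tau_k}\int_{t_k}^{t_n}|m_t(z_k)|\,\dd t.
\]
We claim that $\cJ\le C+\cJ_0$ with $\norm{\cJ_0}_\psi\le C\Psi$.

Let $t$ belong to a level $r>k$, and put $\cI'=[-2+\kappa/2,2-\kappa/2]$. Write $z(t;E')$ and $\delta(t;E')$ for the quantities associated with $E'\in\cI'$. Let $p_y(u)=y/(u^2+y^2)$. For $\tau_r\le y\le1$ and real $\lambda$,
\[
p_y(\lambda-E)\le C+C\int_{\cI'}p_y(E'-E)\,\im\frac1{\lambda-z(t;E')}\,\dd E'.
\]
Indeed, the left-hand side is bounded if $|\lambda-E|\ge\kappa/4$. Otherwise we restrict the integral to $|E'-\lambda|\le\tau_r$, where the first factor is at least $c\,p_y(\lambda-E)$ and the second is at least $c/\tau_r$. Averaging over the eigenvalues of $H(t)$ gives
\[
\im m_t(E+\ii y)\le C+C\int_{\cI'}p_y(E'-E)\,|\delta(t;E')|\,\dd E'.
\]
By Proposition \ref{prop:low}(iii), applied with $\kappa/2$, the integral has $\psi$-norm at most $C\Psi$.

Next we apply the second bound of \eqref{harnack} along the points $z(t)$, $E+\ii\tau_r$, $E+\ii\tau_{r-1},\dots,E+\ii\tau_k$, $z_k$. This yields
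\[
|m_t(z_k)|\le1+|\delta(t)|+C\sum_{j=k}^r\im m_t(E+\ii\tau_j).
\]
The claim follows, since $\sum_{r>k}2^{k-r}(r-k+1)\le C$.

\medskip\noindent\textbf{Step 3. Conclusion.}
Evaluate $M$ at time $t_n$ and put $\cE=\exp(qM-q^2[M]/2)$. Proposition \ref{prop:flow}(i) and Step 2 give
\[
Y_*^q=\cE\,e^{q(q-1)\sigma^2k/2}\,e^{\Xi},\qquad|\Xi|\le K+C\bigl(|\log Y(t_{r_0})|+\cR+\cJ_0\bigr).
\]
Since $[M]\le2\sigma^2k+C$, we have $\E\cE=1$ and $\E\cE^p\le\exp\bigl(Cp(p-1)(1+k/W)\bigr)$ for $p\ge1$. Take conjugate exponents $p,p'$ with $p'=W^{1/3}$. H\"older's inequality, \eqref{Rexp} and \eqref{psi} give
\[
\E\bigl[\cE e^{|\Xi|}\bigr]\le\norm{\cE}_p\,\norm{e^{|\Xi|}}_{p'}\le K\exp(CkW^{-4/3}\log^2W)\le K2^{k\vartheta}.
\]
By Cauchy--Schwarz, $\E[\cE e^{-|\Xi|}]\ge1/\E[\cE e^{|\Xi|}]$. The theorem follows from \eqref{sigma} and $K^{-1}\le2^k\eta\le K$. \qed

\subsection{Proof of Theorem \ref{th:multi}}

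For $E\in\cI$ put $\theta_\alpha=(1+N^2(\lambda_\alpha-E)^2)^{-1}$, $p_\alpha=|u_\alpha(1)|^2$ and $Y_E=\im G_{11}(E+\ii/N)$. Then
\[
Y_E=N\sum_\alpha\theta_\alpha p_\alpha,\qquad\sum_\alpha\theta_\alpha=\im f_n(E+\ii/N).
\]
By Proposition \ref{prop:low}(iii), for large $n$ the event $\Omega=\{|\delta(t_n)|\le\log N\}$ has probability at least $1-N^{-2Q-2}$. On $\Omega$, \eqref{harnack} gives $\sum_\alpha\theta_\alpha\le K\log N$.

Thus on $\Omega$ at most $K\log N$ eigenvalues lie within $1/N$ of $E$, and each of them has $p_\alpha\le2Y_E/N$. Theorem \ref{th:ldos} yields
\begin{equation}\label{window}
\E\sum_{|\lambda_\alpha-E|\le1/N}p_\alpha^q\le K(\log N)\,N^{-q+q(q-1)\gamma(E)+\vartheta},\qquad0<q\le Q.
\end{equation}
By symmetry $I_q(J)=\E\sum_{\lambda_\alpha\in J}p_\alpha^q$. Covering $J$ by $O(N)$ such windows proves the upper bound.

For the lower bound, choose a compact interval $J'$ of positive length in the interior of $J$ on which $\gamma\ge\gamma_J-W^{-2}$. For $E\in J'$, the eigenvalues outside $J$ contribute at most $K_J/N$ to $Y_E$. So on $\Omega$, H\"older's inequality gives
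\[
Y_E^q\le2^qN^q(K\log N)^{q-1}\sum_{\lambda_\alpha\in J}\theta_\alpha p_\alpha^q+(2K_J/N)^q.
\]
Outside $\Omega$ we use $Y_E\le N$. We take expectations, apply the lower bound of Theorem \ref{th:ldos}, and integrate over $E\in J'$, using $\int\theta_\alpha\,\dd E\le\pi/N$. For large $n$ the result is
\[
I_q(J)\ge K_J^{-1}(\log N)^{1-q}\,N^{1-q+q(q-1)(\gamma_J-W^{-2})-\vartheta},
\]
which proves the claim. \qed

\subsection{Proof of Theorem \ref{th:supp}}

Put $h=W^{-1/8}$, and choose $C_1$ so large that
\begin{equation}\label{C1}
h\varsigma-h^2\gamma(E)\ge5\vartheta\qquad\text{for all }E\in\cI.
\end{equation}
If $1\notin\cT_\alpha$ then, with $\gamma=\gamma(\lambda_\alpha)$,
\[
p_\alpha\le p_\alpha^{1+h}N^{h(1-\gamma-\varsigma)}+p_\alpha^{1-h}N^{-h(1-\gamma+\varsigma)}.
\]
On a window of width $2/N$, the quantity $N^\gamma$ varies by a bounded factor. By \eqref{window} with $q=1\pm h$, each window contributes at most $K(\log N)N^{-1+h^2\gamma-h\varsigma+\vartheta}$ in expectation. Summing over windows and sites, we get for large $n$
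\[
\E\sum_{\lambda_\alpha\in\cI}\ \sum_{x\notin\cT_\alpha}|u_\alpha(x)|^2\le N^{1-3\vartheta}.
\]
Markov's inequality gives the statement on the eigenvectors.

It remains to count the eigenvalues. Let $\phi$ be a nonzero smooth function with values in $[0,1]$ and support in $\cI$. Then
\[
\avg{\phi(H)}=\frac1\pi\int\phi(E)\im f_n(E+\ii/N)\,\dd E+o(1).
\]
Proposition \ref{prop:low}(iii) and \eqref{harnack} give $\E\im f_n(E+\ii/N)\ge1/K$. The Poincar\'e inequality gives $\var\avg{\phi(H)}=O(1/N)$. Hence, with probability tending to one, the support of $\phi$ contains a positive fraction of the eigenvalues. \qed

\subsection{Proof of Theorem \ref{th:sc}}

Let $\Pi_n$ be the projection onto the first $N_n$ coordinates, and extend $\Phi_r$ by zero. By \eqref{model},
\[
\Pi_nH_\infty=H_n\Pi_n+T_n,\qquad T_n=\Pi_n\sum_{r>n}\sqrt{\tau_r}\,\Phi_r.
\]
Since $\E\norm{\Phi_r}\le C$, we have $\norm{T_n}\to0$ almost surely.

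If $H_\infty^*\mathbf v=\pm\ii\mathbf v$, then $(H_n\mp\ii)\Pi_n\mathbf v=-T_n\mathbf v$, so $\mathbf v=0$. This proves essential self-adjointness. The same identity, applied to $(H_\infty-z)^{-1}\mathbf e_x$, shows that the resolvent entries of $H_n$ converge to those of $H_\infty$. Moreover, every eigenvalue of $H_n$ lies within $\norm{T_n}$ of the spectrum of $H_\infty$. The eigenvalue count in the previous proof then shows that this spectrum contains $\cI$. By Fatou's lemma, the upper bound of Theorem \ref{th:ldos} holds for $H_\infty$ and all $\eta\in(0,1]$.

Let $\eta=2^{-j}$, and let $\mathcal B_j$ be the set of $E\in\cI$ for which
\[
\varrho_x([E-\eta,E+\eta])\notin[\eta^{1-\gamma(E)+\varsigma},\eta^{1-\gamma(E)-\varsigma}].
\]
Partition $\cI$ into $O(1/\eta)$ intervals $J_i$ of length at most $\eta$. Pick $E_i\in J_i$, and put $\gamma_i=\gamma(E_i)$ and $Y_i=\im((H_\infty-E_i-\ii\eta)^{-1})_{xx}$. For $E\in J_i$,
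\[
\varrho_x(J_i)\le\varrho_x([E-\eta,E+\eta])\le5\eta Y_i.
\]
Consequently
\[
\varrho_x(\mathcal B_j\cap J_i)\le C(\eta Y_i)^{1+h}\eta^{-h(1-\gamma_i-\varsigma)}+C(\eta Y_i)^{1-h}\eta^{h(1-\gamma_i+\varsigma)}.
\]
Taking expectations and using \eqref{C1}, we get $\E\varrho_x(\mathcal B_j)\le K\eta^{4\vartheta}$. This is summable in $j$. So almost surely, $\varrho_x$-almost every $E$ lies in only finitely many $\mathcal B_j$. Monotonicity in $\eta$ gives the stated bound.

The local dimension is $0$ at an atom, and it is $1$ almost everywhere with respect to an absolutely continuous component. Both values are excluded. \qed

\section{Proof of Proposition \ref{prop:low}}\label{sec:low}

For $r\ge r_0$ define
\[
\mathbf S_r=\{z:\im z\ge\eps\tau_r\},\qquad\ell_r(z)=|z-z_r|/\tau_r,\qquad c_r=f_r(z_r)-\mu,
\]
and
\[
\Gamma_r=\sup_{z\in\mathbf S_r}\bigl(|f_r(z)-\mu|-\eps\ell_r(z)\bigr).
\]
Then $|c_r|\le\Gamma_r<\infty$. A tilde denotes the same quantity for $\widetilde H_r$, and we put $\Delta_r=\frac12(\Gamma_{r-1}+\widetilde\Gamma_{r-1})$.

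The functional $\Gamma_r$ is convex in $f_r$, and it controls $f_r$ on a whole half-plane. This lets us follow configurations that are far from typical. We need two lemmas, which are proved in Section \ref{sec:lemmas}.

\begin{lemma}[First level]\label{lem:first}
We have $\norm{\Gamma_{r_0}}_\psi\le C\nu\log W$.
\end{lemma}

\begin{lemma}[One level]\label{lem:level}
Let $r>r_0$, and take all norms conditionally on $\cG_{r-1}$ and $\widetilde H_{r-1}$. There is a $\cG_r$-measurable $\xi_r\ge0$ with $\norm{\xi_r}_\psi\le C\nu\log W$ such that, with $\Lambda_r=\frac65\Delta_r+\xi_r$, the following hold.
\begin{itemize}
\item[(a)] For all $z\in\mathbf S_r$, $|f_r(z)-\mu|\le\Lambda_r+\frac23\eps\ell_r(z)$. In particular $\Gamma_r\le\Lambda_r$.
\item[(b)] The bounds \eqref{hyp} hold.
\item[(c)] For $t_{r-1}<t\le t_r$, $\norm{(|\delta(t)|-2\Delta_r)_+}_\psi\le C\nu$.
\item[(d)] We have $c_r=\frac12(c_{r-1}+\widetilde c_{r-1})+e_r$, where $\norm{e_r}_2\le C(\nu+\eps\Delta_r+\Delta_r^2)$.
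\end{itemize}
\end{lemma}

We prove by induction that for all $r\ge r_0$,
\begin{equation}\label{induction}
\E e^{\Gamma_r/\Psi}\le\frac{11}{10},\qquad\E\Gamma_r\le\frac\Psi{100}.
\end{equation}
For $r=r_0$ this follows from Lemma \ref{lem:first}. Assume it for all levels below $r$. Then $\norm{\Delta_k}_\psi\le\Psi$ for $r_0<k\le r$. Lemma \ref{lem:level} gives, for these $k$ and for $t$ in level $k$, the unconditional bounds
\begin{equation}\label{conseq}
\norm{\Lambda_k}_\psi+\norm{\delta(t)}_\psi\le C\Psi,\qquad\norm{e_k}_2\le C\eps\Psi.
\end{equation}
None of the constants below depends on $r$, and $o(1)$ refers to $W\to\infty$.

\medskip\noindent\textbf{Step 1. The exponential moment.}
For $x\ge0$ we have $e^{3x/5}\le1+\frac35x+\frac9{25}(e^x-1)$. Also $\Gamma_r\le\frac35(\Gamma_{r-1}+\widetilde\Gamma_{r-1})+\xi_r$. Independence and \eqref{psi} give
\[
\E e^{\Gamma_r/\Psi}\le\bigl(\E e^{3\Gamma_{r-1}/(5\Psi)}\bigr)^2(1+o(1))\le(1.042)^2(1+o(1))\le\frac{11}{10}.
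\]

\medskip\noindent\textbf{Step 2. The variance of $c_r$.}
By Lemma \ref{lem:level}(d), independence and \eqref{conseq},
\[
(\var c_k)^{1/2}\le2^{-1/2}(\var c_{k-1})^{1/2}+C\eps\Psi.
\]
Since $\norm{c_{r_0}}_2\le C\nu\log W\le\eps\Psi$, it follows that $(\var c_r)^{1/2}\le C\eps\Psi$.

\medskip\noindent\textbf{Step 3. The mean of $c_r$.}
Lemma \ref{lem:level}(d) gives $|\E c_k-\E c_{k-1}|\le C\eps\Psi$. This is not summable in $k$, so we need a second bound.

On level $k$, taking the trace in \eqref{itofixed} gives
\begin{equation}\label{dmean}
\frac{\dd}{\dd t}\E\delta(t)=\frac12\E\,\partial_z(m_t-\mu)^2+\frac b{2N_k}\E\,\partial_z^2(m_t-\mu),
\end{equation}
evaluated at $z(t)$. The diagonal entries of $H(t)$ are i.i.d.\ Gaussian with variance at least $1/(2W)$. Hence $X=\avg{H(t)}$ is Gaussian, with variance at least $1/(2WN_k)$, and it is independent of $H(t)-X$.

For fixed $H(t)-X$, the function $m_t$ depends on $z$ and $X$ only through $z-X$. So we may replace $\partial_z$ by $-\partial_X$ and integrate by parts in $X$. For $F=m_t-\mu$ or $F=(m_t-\mu)^2$ this gives
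\[
|\E\,\partial_zF|\le C(WN_k)^{1/2}\norm F_2,\qquad|\E\,\partial_z^2F|\le CWN_k\norm F_2.
\]
By \eqref{conseq}, the right-hand side of \eqref{dmean} is therefore at most $CW2^{k/2}$ in absolute value. At the start of the level, $\E\delta(t)$ equals $\E c_{k-1}$. Integrating over a time $\tau_k$, we get $|\E c_k-\E c_{k-1}|\le CW2^{-k/2}$.

Combining the two bounds,
\[
|\E c_r|\le\eps\Psi+C\sum_{k>r_0}\min\{\eps\Psi,\,W2^{-k/2}\}\le C\eps\Psi\log W.
\]

\medskip\noindent\textbf{Step 4. From $c_r$ to $\Gamma_r$.}
Put $R=\frac12\im\mu$. We claim that $\Gamma_r=|c_r|$ whenever $\Lambda_r\le R\eps/12$.

Let $z\in\mathbf S_r$ and $\ell=\ell_r(z)$. If $\ell\ge3\Lambda_r/\eps$, then Lemma \ref{lem:level}(a) gives $|f_r(z)-\mu|\le\eps\ell$. Otherwise $\ell\le R/4$. Cauchy's formula on the circle $\ell_r=R$, which lies in $\mathbf S_r$, then gives
\[
|f_r(z)-f_r(z_r)|\le\ell\,\frac{\Lambda_r+\frac23\eps R}{R-\ell}\le\eps\ell.
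\]
This proves the claim.

In all cases, therefore, $\Gamma_r\le|c_r|+C\Lambda_r^2/\eps$. By Steps 2 and 3,
\[
\E\Gamma_r\le C\eps\Psi\log W+C\Psi^2/\eps\le\Psi/100.
\]
This completes the proof of \eqref{induction}.

\medskip
To conclude, set $\Lambda_{r_0}=\zeta_{r_0}=\Gamma_{r_0}$, and $\zeta_r=\frac35\widetilde\Gamma_{r-1}+\xi_r$ for $r>r_0$. Part (i) of the proposition is Lemma \ref{lem:level}(b). Part (ii) follows from $\Gamma_{r-1}\le\Lambda_{r-1}$, from \eqref{induction}, and from the independence of $\widetilde H_{r-1}$ and $\cG_{r-1}$. Part (iii) follows from \eqref{conseq} and Lemma \ref{lem:first}. \qed

\section{Proofs of Lemmas \ref{lem:first} and \ref{lem:level}}\label{sec:lemmas}

We begin with two auxiliary results. The first one makes a pointwise bound uniform in $z$.

\begin{lemma}\label{lem:net}
Let $m$ be the Stieltjes transform of a random probability measure, and let $\Lambda\ge0$ be deterministic. Suppose that for all $z\in\mathbf S_r$ and $p\ge2$,
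\[
\P\bigl(|m(z)-\mu|>\Lambda+\tfrac35\eps\ell_r(z)+p\nu\bigr)\le e^{-p}.
\]
Then there is $\xi\ge0$ with $\norm\xi_\psi\le C\nu\log W$ such that
\[
|m(z)-\mu|\le(1+C/W)\Lambda+\tfrac23\eps\ell_r(z)+\xi\qquad\text{for all }z\in\mathbf S_r.
\]
\end{lemma}

\begin{proof}
Let $\mathcal N$ be the intersection of $\mathbf S_r$ with the square grid through $z_r$ of mesh $\eps\tau_r/W$. Put
\[
\xi_0=\sup_{z\in\mathcal N}\bigl(|m(z)-\mu|-\Lambda-\tfrac{19}{30}\eps\ell_r(z)\bigr)_+.
\]
At most $C(j+1)W^3$ grid points satisfy $j\le\ell_r<j+1$. Since $\eps\ge30\nu$, a union bound gives
\[
\P(\xi_0>p\nu)\le\sum_{j\ge0}C(j+1)W^3e^{-p-j}\le CW^3e^{-p}.
\]
Hence $\norm{\xi_0}_\psi\le C\nu\log W$. Every $z'\in\mathbf S_r$ is within $2\eps\tau_r/W$ of some $z\in\mathcal N$. By \eqref{harnack}, $|m(z')-m(z)|\le CW^{-1}(1+|m(z)-\mu|)$. The claim follows with $\xi=2\xi_0+C/W$.
\end{proof}

The second result is the self-consistent equation for the lowest mode. It holds for an arbitrary initial matrix, with errors that do not depend on the level. Put $L=W^{-1}\eps^{-2}$, so that $CL\le\nu$.

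\begin{lemma}\label{lem:step}
Let $A$ be a deterministic $N_r\times N_r$ matrix of class $\beta$, and let $f(z)=\avg{(A-z)^{-1}}$. For $0\le s\le\tau_r$ and $z\in\mathbf S_r$ put
\[
m=\avg{(A+\sqrt s\,\Phi_r-z)^{-1}},\qquad\mathfrak m=\E m,\qquad y=\im\mathfrak m,\qquad\omega=z+s\mathfrak m.
\]
Then, for $p\ge2$,
\[
\norm{m-\mathfrak m}_p\le C\bigl(L\sqrt{py}+pL^2\bigr),\qquad|\mathfrak m-f(\omega)|\le8Ly.
\]
\end{lemma}

\begin{proof}
Let $G$ be the resolvent defining $m$, and let $\eta=\im z\ge\eps\tau_r$. Lemma \ref{lem:gauss}(ii) and the Ward identity give
\[
|\nabla m|^2\le\frac{2s\im m}{N_r^2\eta^3}\le8\eps L^2\im m.
\]
Hence $\var m\le8\eps L^2y$. Moreover $x=\norm{m-\mathfrak m}_p$ satisfies $x\le C\sqrt p\,L(y+x)^{1/2}$, which is the first bound.

By Lemma \ref{lem:gauss}(i),
\[
(A-\omega)\E G=1+s\,\E[(m-\mathfrak m)G]+\frac{bs}{N_r}\E G^2.
\]
We multiply by $g=(A-\omega)^{-1}$ and take the normalized trace:
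\[
\mathfrak m-f(\omega)=s\,\E[(m-\mathfrak m)\avg{gG}]+\frac{bs}{N_r}\E\avg{gG^2}.
\]
Put $y_0=\im f(\omega)$. The Cauchy--Schwarz inequality and the Ward identity give
\[
\E|\avg{gG}|^2\le\frac{y_0y}{\eta\im\omega},\qquad\E|\avg{gG^2}|^2\le\frac{y_0y}{\eta^3\im\omega}.
\]
For the first term we use $\im\omega\ge sy$, and for the second $\im\omega\ge\eta$. This yields
\[
|\mathfrak m-f(\omega)|\le(\sqrt8+2)L\sqrt{yy_0}\le5L\sqrt{yy_0}.
\]
Taking imaginary parts shows that $y_0\le2y$, and the second bound follows.
\end{proof}

\subsection{Proof of Lemma \ref{lem:first}}

Let $r=r_0$ and $z\in\mathbf S_r$, so that $\im z\ge\eps^3/2$. Let $G$ be the resolvent of $H_r$. Since $S_{xy}\le1/W$, Lemma \ref{lem:gauss}(ii) gives
\[
\var G_{xx}\le CW^{-1}\eps^{-12},\qquad\norm{f_r(z)-\E f_r(z)}_p\le C\sqrt p\,W^{-1}\eps^{-6}.
\]
By symmetry, $\E G_{xx}=\E f_r(z)=:w$ for every $x$. Lemma \ref{lem:gauss}(i) and the identity $H_rG=1+zG$ then give
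\[
|1+zw+(1-\tau_r)w^2|\le CW^{-1}\eps^{-12}.
\]
We have the factorization
\[
1+z_rw+(1-\tau_r)w^2=(w-\mu)\bigl((1-\tau_r)w-\bar\mu\bigr).
\]
Since $\im w>0$, the last factor has modulus at least $c(1+|w|)$. Therefore
\[
|w-\mu|\le CW^{-1}\eps^{-12}+C|z-z_r|\le\nu+C\eps^2\ell_r(z).
\]
By Markov's inequality, the hypothesis of Lemma \ref{lem:net} holds with $\Lambda=0$. The claim follows. \qed

\subsection{Proof of Lemma \ref{lem:level}}

Write $\tau=\tau_r$, $\Delta=\Delta_r$ and $R=\frac12\im\mu$. We apply Lemma \ref{lem:step} to $A=H_{r-1}\oplus\widetilde H_{r-1}$, with $s=t-t_{r-1}$. Then $f=\frac12(f_{r-1}+\widetilde f_{r-1})$, so
\begin{equation}\label{fbound}
|f(\omega)-\mu|\le\Delta+\frac{\eps|\omega-z_{r-1}|}{2\tau}\qquad\text{whenever }\im\omega\ge2\eps\tau.
\end{equation}

We call a pair $(t,z)$ in level $r$ \emph{admissible} if either $t=t_r$ and $z\in\mathbf S_r$, or $|z-z(t)|\le R\tau$. In the second case $\im z\ge2\eps\tau$. For an admissible pair put
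\[
\ell=|z-z(t)|/\tau,\qquad a=|\mathfrak m-\mu|.
\]
Since $z(t)=z_{r-1}-s\mu$, we have $\omega-z_{r-1}=z-z(t)+s(\mathfrak m-\mu)$. Hence $|\omega-z_{r-1}|\le\tau(\ell+a)$.

\medskip\noindent\textbf{Step 1. The conditional mean.}
We claim that
\begin{equation}\label{abound}
a\le(1+C\eps)(\Delta+\eps\ell/2+8L).
\end{equation}
If $\im\omega\ge2\eps\tau$, then \eqref{fbound} and Lemma \ref{lem:step} give
\begin{equation}\label{aineq}
a\le\Delta+\tfrac12\eps(\ell+a)+8L(1+a),
\end{equation}
and \eqref{abound} follows.

If $\im\omega<2\eps\tau$, then $t=t_r$ and $y<\eps$. In particular $a\ge R$. The point $\omega'=\omega+\ii\eps\tau$ is covered by \eqref{fbound}, and \eqref{harnack} gives
\[
|f(\omega')-f(\omega)|\le2\im f(\omega)\le4y\le4\eps.
\]
So \eqref{aineq} holds with an extra term $5\eps\le5\eps a/R$ on the right, and \eqref{abound} follows again.

\medskip\noindent\textbf{Step 2. The fluctuation.}
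Since $y\le1+a$ and $L\le\eps$, Lemma \ref{lem:step} gives
\begin{equation}\label{fluct}
\norm{m_t(z)-\mathfrak m}_p\le C(pL+\eps a).
\end{equation}
By Markov's inequality and \eqref{abound}, every admissible pair satisfies
\begin{equation}\label{point}
\P\bigl(|m_t(z)-\mu|>\tfrac{11}{10}\Delta+\tfrac35\eps\ell+p\nu\bigr)\le e^{-p},\qquad p\ge2.
\end{equation}
Taking $z=z(t)$ proves (c). Taking $t=t_r$ and applying Lemma \ref{lem:net} proves (a), with the variable $\xi$ of that lemma in place of $\xi_r$.

For (b), put $F(t,z)=(|m_t(z)-\mu|-\frac{11}{10}\Delta-\frac35\eps\ell)_+$ and
\[
\xi'=\frac1\tau\int_{t_{r-1}}^{t_r}\Bigl(F(t,z(t))+\int_0^{2\pi}F\bigl(t,z(t)+R\tau e^{\ii\phi}\bigr)\frac{\dd\phi}{2\pi}\Bigr)\dd t.
\]
By \eqref{point} and the triangle inequality, $\norm{\xi'}_\psi\le C\nu$. Set $\xi_r=\xi+\xi'$. The first bound in \eqref{hyp} is then immediate, and the second follows from Cauchy's formula for $m_t'$ and $m_t''$.

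\medskip\noindent\textbf{Step 3. The centre.}
Take $t=t_r$ and $z=z_r$. Then $a\le C(\Delta+L)$, $|\omega-z_{r-1}|=\tau a$ and $\im\omega\ge2\eps\tau$. We claim that
\begin{equation}\label{centre}
|f(\omega)-f(z_{r-1})|\le Ca(\Delta+\eps).
\end{equation}
If $a\le R$, this is Cauchy's estimate on the disc of radius $2R\tau$ around $z_{r-1}$, where $|f-\mu|\le\Delta+\eps$ by \eqref{fbound}. If $a>R$, then \eqref{fbound} bounds the left-hand side by $2\Delta+\eps a/2$, which again gives \eqref{centre}.

Finally,
\[
e_r=f_r(z_r)-f(z_{r-1})=\bigl(f_r(z_r)-\mathfrak m\bigr)+\bigl(\mathfrak m-f(\omega)\bigr)+\bigl(f(\omega)-f(z_{r-1})\bigr).
\]
We bound the three terms by \eqref{fluct}, Lemma \ref{lem:step} and \eqref{centre}, respectively. This proves (d). \qed

\end{document}
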